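\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, geometry, booktabs, hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\Var}{\mathrm{Var}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{On Quantum Query Algorithms with a Small Number of Qubits\\and Unlimited Classical Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider whether classical memory can substitute for quantum memory in the query model. The question is: ``can every quantum query algorithm on $N$ input bits be simulated, with polynomially more queries, using $O(\log N)$ qubits and unlimited classical memory?'' We show that it cannot, and that no fixed polylogarithmic number of qubits suffices.
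First, for fixed $0<\epsilon<1/2$ and every $q$ between $\log N$ and $N^{1/2-\epsilon}$, we give a partial Boolean function that is computable with $O(q/\log N)$ queries and $O(q)$ qubits, but requires $\Omega(N^{1/2-\epsilon})$ queries with $q$ qubits. Since $k$ queries never need more than $O(k\log N)$ qubits, the qubit threshold is optimal up to a constant factor.
Second, we give a total function for which a polylogarithmic limit on the number of qubits raises the query complexity to the power $3/2-o(1)$.
In addition, we show that shadow tomography of $M$ observables on $n$ qubits requires either $\frac12\log M-O(n)$ qubits of memory or $\Omega(2^{n/2})$ copies.
The functions come from a random construction. The proofs adapt the method that Song and Parrilo \cite{SP} developed for positive semidefinite factorizations with many small blocks.
\end{abstract}

\section{Introduction}\label{sec:intro}
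Many quantum speedups are formulated in the query model. To compute a Boolean function $F$ of an input $y\in\{-1,1\}^N$, an algorithm prepares and measures a state
\begin{equation}\label{eqn:query}
 U_T(O_y\otimes I)U_{T-1}\cdots U_1(O_y\otimes I)\,v,\qquad O_y=\mathrm{diag}(1,y_1,\dots,y_N),
\end{equation}
where $v$ and the unitaries $U_t$ do not depend on $y$. Only the number $T$ of queries is charged, and the dimension of the state is free. Some algorithms make little use of this freedom: those of Grover \cite{Grover} and Simon \cite{Simon} need $O(\log N)$ qubits and some classical postprocessing. Others, such as the algorithms for element distinctness \cite{Ambainis} and for general hidden subgroups \cite{EHK}, keep many query registers in superposition at once.

Qubits are far more expensive than classical bits, so one would like to know whether the second kind of algorithm is ever necessary. A small device could measure often, store all the outcomes, and compensate for the lost coherence with extra queries. This leads to the question addressed here:
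\begin{quote}\emph{
``Can every quantum query algorithm be simulated, with polynomially more queries, by a device that has $O(\log N)$ qubits and unlimited classical memory?''}
\end{quote}
Query--space tradeoffs for problems with short outputs appear in Aaronson's list of open problems \cite{AarOpen}. When classical memory is free, even counting arguments give nothing, because every function can be computed with $N$ queries and no qubits.

\paragraph{Contributions}
We answer the question in the negative. Let $Q(F)$ be the bounded-error quantum query complexity of $F$. Let $Q_q(F)$ be the same quantity for algorithms that carry at most $q$ qubits, and any number of classical bits, from one query to the next (Definition \ref{def:alg}).

\bigskip\noindent
\emph{Partial Functions. }
For $\log N\le q\le N^{1/2-\epsilon}$, Theorem \ref{thm:partial} gives a function with
\[
 Q(F)=O_\epsilon(q/\log N)\qquad\text{and}\qquad Q_q(F)=\Omega(N^{1/2-\epsilon}).
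\]
For instance, for every constant $C$, some function needs $O(1)$ queries in general but $N^{0.49}$ queries with $C\log N$ qubits. Our function can be computed classically with $O(\sqrt q\,N^{1/2-\epsilon})$ queries. Thus, for polylogarithmic $q$, having $q$ qubits gives almost no speedup, and having a constant factor more gives an exponential one.

\bigskip\noindent
\emph{Total Functions. }
For total functions the gap is at most polynomial, since $O(Q(F)^4)$ classical queries suffice \cite{ABKRT}. Theorem \ref{thm:total} shows that a polynomial gap does occur.

\bigskip\noindent
\emph{Shadow Tomography. }
The expectations of $M$ observables in an $n$-qubit state can be estimated from $\mathrm{poly}(n,\log M)$ copies \cite{AarShadow}. Corollary \ref{coro:shadow} shows that the quantum memory needed for this grows at least linearly with $\log M$, even when $\log M$ is much larger than $n$.

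\bigskip\noindent
\emph{Summary of Results. }
The three separations are collected in Table \ref{tab:summary}.

\begin{table}[t]
\caption{Number of queries (first two rows) or copies (last row). Classical memory is unlimited in both columns. The total function has $N^{O(1)}$ input bits.}
\label{tab:summary}
\centering
\begin{tabular}{lcc}
\toprule
Task & Unlimited qubits & At most $q$ qubits\\
\midrule
Partial function (Theorem \ref{thm:partial}) & $O_\epsilon(q/\log N)$ & $\Omega(N^{1/2-\epsilon})$\\
Total function (Theorem \ref{thm:total}) & $O(qN\log^2N)$ & $\Omega(N^{3/2})$\\
Shadow tomography, $M=2^{2q+5n}$ (Corollary \ref{coro:shadow}) & $\mathrm{poly}(n,q)$ & $\Omega(2^{n/2})$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Discussion and Related Work}
The following comments locate the results and credit the ideas we use.
\begin{itemize}
\item
Song and Parrilo \cite{SP}, extending Fawzi \cite{Fawzi}, bound the number of small positive semidefinite (PSD) blocks needed to approximate the PSD cone. They normalize each block, control its degree-2 harmonic component by hypercontractivity, test that component against a random quadratic form, and pay for the block size in a union bound over a net. We follow this plan, with one block for each classical record of the algorithm. Their bounds deteriorate with the number of blocks, which is unlimited here. We remove this dependence in two ways. The hypercontractive estimate uses the degree of a block in place of a truncation level, and the union bound runs over all possible blocks, through a count of sign patterns.

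\item
Quantum query--space tradeoffs are known for problems with long outputs, such as sorting \cite{KSW} and finding many collisions \cite{HM}. The closest result for short outputs is due to Hao, Huang, and Liu \cite{HHL}, who show that a nested collision-finding problem cannot be solved with the optimal number of queries in small space. To our knowledge, no superpolynomial gap between $Q$ and $Q_q$ was known when $q$ is a large multiple of $\log N$. The analogous question for quantum depth was answered in \cite{CCL,CM}.

\item
Chen, Cotler, Huang, and Li \cite{CCHL} prove lower bounds for learning $n$-qubit states with fewer than $n$ qubits of memory; see \cite{AS} for recent work in that regime. In \cite{CCHL2}, they use large random families of observables to prove a hierarchy for algorithms that measure a bounded number of copies at a time. We borrow from these works the use of a large random family and the one-sided comparison of record probabilities. Our algorithms are more powerful: they need never measure their whole memory, and they make adaptive queries.

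\item
Our hard function is a variant of Simon's problem whose positive instances are signed small-range functions, cf.\ Zhandry \cite{Zhandry}. The algorithm for it is a form of the tests in \cite{EHK,HLM}. The variance estimate is in the spirit of the analysis of Boolean hidden matching \cite{GKKRW}. The total function uses the cheat sheets of Aaronson, Ben-David, and Kothari \cite{ABK}.

\item
Our functions are not explicit (see Remark \ref{rem:explicit}), and our upper bounds count queries and qubits, not gates. The tradeoffs for collision finding and element distinctness that are singled out in \cite{AarOpen} are not resolved here.
\end{itemize}

\paragraph{Organization}
Section \ref{sec:background} lists the tools we need, and Section \ref{sec:model} defines the model. Section \ref{sec:hp} introduces the hard function and gives algorithms for it. The main theorems are stated in Section \ref{sec:statements} and proved in Sections \ref{sec:proof1} and \ref{sec:proof2}.

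\paragraph{Notation}
We write $[N]=\{1,\dots,N\}$ and $H_N=\{-1,1\}^N$. The symbol $\log$ denotes the base-2 logarithm, and $\ln$ the natural one. For vectors, $\|\cdot\|$ is the Euclidean norm and $e_1$ is the first standard basis vector. For $p:H_N\to\RR$, the mean $\bbE p$ and the norms $\|p\|_a$ refer to the uniform measure. We write $A\preceq B$ if $B-A$ is PSD. An algorithm computes a partial function if it is correct with probability at least $2/3$ on every input in the domain.

\section{Background}\label{sec:background}
The facts in this section are standard. Those stated without a reference are proved in Appendix \ref{sec:appendix}.

\subsection{Harmonic Components of Low-degree Functions}
For $p:H_N\to\RR$, let $\proj_\ell\,p$ be the degree-$\ell$ homogeneous part of its multilinear expansion.

\begin{lemma}[Hypercontractivity; \cite{OD}, Chapter 9]\label{lem:hyper}
For $p:H_N\to\RR$ and $0\le\rho\le1$, we have $\sum_\ell\rho^\ell\|\proj_\ell\,p\|_2^2\le\|p\|_{1+\rho}^2$. If $p$ has degree at most $t$, then $\|p\|_2\le e^t\|p\|_1$.
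\end{lemma}

The next lemma takes the place of the degree-2 estimate for bounded functions used in \cite{Fawzi,SP}.

\begin{lemma}\label{lem:level}
Let $p:H_N\to[0,\infty)$ have degree at most $t$ and mean $1$. Then $\|\proj_\ell\,p\|_2^2\le(4et/\ell)^\ell$ for all $\ell\ge1$.
\end{lemma}

\subsection{Sign Patterns and Uniform Convergence}

\begin{lemma}[Warren \cite{Warren}, in the form given in \cite{GJ}]\label{lem:warren}
Let $g_1,\dots,g_M$ be real polynomials of degree at most $E$ in $D$ variables, where $E\ge1$ and $M\ge D$. As $\theta$ ranges over $\RR^D$, the vector $(\mathrm{sign}\,g_x(\theta))_{x\in[M]}\in\{-1,0,1\}^M$ takes at most $(8eEM/D)^D$ values.
\end{lemma}

\begin{lemma}[Vapnik--Chervonenkis; \cite{DGL}, Theorem 12.5]\label{lem:vc}
Let $\mathcal B$ be a family of subsets of a finite probability space that cuts out at most $S$ different subsets from any $M$ points. Let $w_1,\dots,w_M$ be independent samples, and let $\eta>0$. With probability at least $1-8Se^{-M\eta^2/32}$, every $B\in\mathcal B$ satisfies
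\[
 \Big|\tfrac1M\big|\{x\in[M]:w_x\in B\}\big|-\Pr[B]\Big|\le\eta.
\]
\end{lemma}

\subsection{Projections of Random Sign Vectors}

\begin{lemma}\label{lem:tail}
If $P$ is an orthogonal projector on $\RR^N$ of rank at most $r$ and $f$ is uniform in $H_N$, then $\Pr[\|Pf\|^2>4r]\le2^{-r/2}$.
\end{lemma}

\section{Algorithms with a Small Number of Qubits}\label{sec:model}

\subsection{The Model}
We charge only for the qubits that survive from one round to the next. This makes the lower bounds stronger.

\begin{definition}[$(q,T)$-algorithm]\label{def:alg}
Let $d=2^q$. A \emph{$(q,T)$-algorithm} on inputs $y\in H_L$ starts with the state $e_1\in\CC^d$ and an empty record. In each of $T$ rounds it chooses, as an arbitrary function of the record,
\begin{itemize}
\item a finite-dimensional Hilbert space $\cH$ and an isometry $V:\CC^d\to\CC^{L+1}\otimes\cH$, and
\item finitely many linear maps $K_\zeta:\CC^{L+1}\otimes\cH\to\CC^d$ with $\sum_\zeta K_\zeta^*K_\zeta=I$.
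\end{itemize}
From the state $v$, the outcome $\zeta$ occurs with probability $\|K_\zeta(O_y\otimes I)Vv\|^2$. It is appended to the record, and the new state is the normalization of $K_\zeta(O_y\otimes I)Vv$. The output is a function of the final record. We let $Q_q(F)$ be the least $T$ such that some $(q,T)$-algorithm computes $F$.
\end{definition}

This covers every $q$-qubit circuit with intermediate measurements, resets, random bits, and classical control. Operations before a query can be dilated into $V$, and a channel after it can be split into Kraus operators whose index is recorded. Reading the classical memory in superposition is also covered, since $V$ and $K_\zeta$ may depend on the whole record.

\begin{proposition}\label{prop:compress}
If $F$ has $L$ input bits and $q\ge Q(F)\log(L+1)$, then $Q_q(F)=Q(F)$.
\end{proposition}
\begin{proof}
After $t$ queries, the state in \eqref{eqn:query} is a polynomial of degree at most $t$ in $y$ with vector coefficients. It lies in the span of these coefficients, which does not depend on $y$ and has dimension at most $(L+1)^t\le2^q$. We let one map $K_\zeta$ embed this span isometrically in $\CC^d$, and undo the embedding in the next round. Conversely, deferring measurements gives $Q(F)\le Q_q(F)$.
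\end{proof}

\subsection{Records as Small PSD Blocks}

\begin{definition}\label{def:class}
Let $\cP(L,d,T)$ be the set of functions $p:H_L\to[0,\infty)$ of the form
\begin{equation}\label{eqn:product}
 p(y)=\big\|A_T(y)\cdots A_1(y)e_1\big\|^2,\qquad A_t(y)=A_{t,0}+\sum_{i=1}^Ly_iA_{t,i},\qquad A_{t,i}\in\CC^{d\times d}.
\end{equation}
\end{definition}

The class grows with $T$, since identity factors may be inserted. Fixing some of the variables preserves the form \eqref{eqn:product}, with the same $d$ and $T$.

\begin{lemma}\label{lem:record}
For every record $z$ of a $(q,T)$-algorithm, the function $p_z(y)=\Pr[z\mid y]$ belongs to $\cP(L,2^q,T)$.
\end{lemma}
\begin{proof}
The record determines the maps $V$ and $K_\zeta$ of each round $t$. The matrix $A_t(y)=K_\zeta(O_y\otimes I)V$ is affine in $y$, and the product of the conditional probabilities of the outcomes is \eqref{eqn:product}.
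\end{proof}

Cutting the product \eqref{eqn:product} at any position writes $p_z(y)$ as the trace inner product of two $d\times d$ PSD matrices. The acceptance probability is a sum of such terms, as in the factorizations of \cite{SP}. The quantum memory determines the block size, and the classical memory determines the number of blocks.

For total functions we also need the hybrid argument of \cite{BBBV}.

\begin{lemma}\label{lem:hybrid}
Suppose that $y,y'$ differ only on a set $J$ of positions, and that the acceptance probabilities of a $(q,T)$-algorithm on them differ by at least $1/3$. Let $\omega_t$ be the probability, on input $y$, that measuring the address register $\CC^{L+1}$ just before query $t$ gives an element of $J$. Then $\frac1T\sum_t\omega_t\ge\frac{1}{36T^2}$.
\end{lemma}
\begin{proof}
Store the record coherently, so that the algorithm is a sequence of isometries and queries. Replace $O_y$ by $O_{y'}$ one query at a time, starting from the last. Replacing query $t$ moves the final unit vector by at most $2\sqrt{\omega_t}$. The distance between the final vectors bounds their trace distance, so $1/3\le2\sum_t\sqrt{\omega_t}$. Cauchy--Schwarz completes the proof.
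\end{proof}

\section{The Hidden Partition Problem}\label{sec:hp}
A \emph{signed partition} with $r$ parts is a pair $w=(h,s)$ with $h:[N]\to[r]$ and $s\in H_N$. For $\gamma\in\RR^r$, define $f^{w,\gamma}\in\RR^N$ by
\[
 f^{w,\gamma}_i=s_i\,\gamma_{h(i)}.
\]
These vectors form a subspace of dimension at most $r$. Let $P_w$ be the orthogonal projector onto it.

\begin{definition}[hidden partition problem]\label{def:hp}
Let $r\le N/8$, and let $\cW=(w_1,\dots,w_M)$ be a list of signed partitions with $r$ parts. For $f\in H_N$, set
\[
 \HP_\cW(f)=\begin{cases}1&\text{if }P_{w_x}f=f\text{ for some }x\in[M],\\ 0&\text{if }\|P_{w_x}f\|^2\le4r\text{ for all }x\in[M].\end{cases}
\]
\end{definition}
\noindent
The two cases are disjoint because $\|f\|^2=N>4r$. The list $\cW$ is part of the definition of the function, so algorithms may depend on it arbitrarily.

\subsection{A Quantum Algorithm}

\begin{proposition}\label{prop:upper}
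If $(N/4r)^k\ge9M$, then $\HP_\cW$ can be computed with $k$ nonadaptive queries followed by one projective measurement on $k\lceil\log N\rceil$ qubits.
\end{proposition}
\begin{proof}
One query prepares $f/\sqrt N$, so $k$ queries prepare $\psi=(f/\sqrt N)^{\otimes k}$. Let $A=\sum_xP_{w_x}^{\otimes k}$, and let $\Pi$ be the spectral projector of $A$ for the interval $[1/3,\infty)$. The algorithm measures $\{\Pi,I-\Pi\}$ and accepts on $\Pi$.

If $P_{w_x}f=f$, then $\psi\psi^*\preceq P_{w_x}^{\otimes k}\preceq A$. Hence
\[
 (I-\Pi)\psi\psi^*(I-\Pi)\preceq(I-\Pi)A(I-\Pi)\preceq\tfrac13I,
\]
and the rejection probability $\|(I-\Pi)\psi\|^2$ is at most $1/3$. If $\HP_\cW(f)=0$, then $\Pi\preceq3A$ gives $\psi^*\Pi\psi\le3M(4r/N)^k\le1/3$.\end{proof}

\subsection{A Classical Algorithm}
The next bound is not needed for the separations. It shows that our lower bound for $\HP_\cW$ is nearly tight.

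\begin{proposition}\label{prop:classical}
If $\ln(6M)\le r/2$, then a randomized algorithm computes $\HP_\cW$ with at most $84\sqrt{r\ln(6M)}$ queries.
\end{proposition}
\begin{proof}
Let $\lambda=14\sqrt{r\ln(6M)}$, and select each position independently with probability $1-e^{-\lambda/N}$. If more than $6\lambda$ positions are selected, which has probability at most $1/6$, accept. Otherwise query them, and accept if and only if the answers agree with some $f^{w_x,\gamma}$. Positive instances are always accepted.

Fix a negative instance $f$ and an element $w=(h,s)$ of $\cW$. Let $u_a$ and $v_a$ count the positions $i\in h^{-1}(a)$ with $s_if_i=1$ and $s_if_i=-1$, respectively. Summing over nonempty parts,
\[
 \sum_a\frac{(u_a-v_a)^2}{u_a+v_a}=\|P_wf\|^2\le\frac N2 .
\]
By Cauchy--Schwarz, $\sum_a|u_a-v_a|\le N/\sqrt2$, and therefore $\sum_a\min\{u_a,v_a\}\ge N/7$.

Put $\tau_a=\lambda\min\{u_a,v_a\}/N$. The answers are consistent with $w$ only if no part shows both signs. This has probability at most $\exp(-\sum_a\varphi(\tau_a))$, where
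\[
 \varphi(\tau)=-\ln\big(1-(1-e^{-\tau})^2\big)=\tau-\ln(2-e^{-\tau}).
\]
The function $\varphi$ is convex and increasing on $[0,\infty)$, and $\varphi(\tau)\ge(1-e^{-\tau})^2\ge\tau^2/4$ on $[0,3/2]$. Since $\lambda/(7r)\le\sqrt2$, Jensen's inequality gives $\sum_a\varphi(\tau_a)\ge r\varphi(\lambda/(7r))\ge\ln(6M)$. A union bound over $\cW$ shows that the total error is at most $1/6+1/6$.
\end{proof}

\section{Lower Bounds on the Number of Qubits}\label{sec:lower}

\subsection{Theorem Statements}\label{sec:statements}
We begin with partial functions.

\begin{theorem}\label{thm:partial}
Fix $0<\epsilon<1/2$. For all sufficiently large $N$ and every integer $q$ with $\log N\le q\le N^{1/2-\epsilon}$, there is a partial Boolean function $F$ on $N$ bits such that
\[
 Q(F)\le\Big\lceil\frac{5q}{\epsilon\log N}\Big\rceil\qquad\text{and}\qquad Q_q(F)>\frac{N^{1/2-\epsilon}}{400}.
\]
The upper bound is attained by a nonadaptive algorithm on $O(q/\epsilon)$ qubits.
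\end{theorem}
\noindent
Consequently, the compression in Proposition \ref{prop:compress} cannot be improved by more than a constant factor, even if the simulation is allowed $N^{1/2-\epsilon}/400$ queries. The second theorem removes the promise on the input.

\begin{theorem}\label{thm:total}
For all sufficiently large $N$ and every integer $q$ with $\log N\le q\le\sqrt N$, there is a total Boolean function $G$ on $N^{O(1)}$ bits such that
\[
 Q(G)=O(qN\log^2N)\qquad\text{and}\qquad Q_q(G)=\Omega(N^{3/2}).
\]
The upper bound is attained with $O(q\log N)$ qubits and classical memory.
\end{theorem}

For the last statement, consider a learner that receives copies of an unknown state one at a time. It may apply any operation jointly to the new copy and its memory. Between copies, it keeps $q$ qubits and unlimited classical information.

\begin{corollary}\label{coro:shadow}
For all sufficiently large $n$ and all integers $0\le q\le2^{n-6}$, there are $M=2^{2q+5n}$ projectors on $n$ qubits with the following property. Any such learner that, for every pure state, estimates all their expectations to within $1/5$ with probability at least $2/3$ uses $\Omega(2^{n/2})$ copies.
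\end{corollary}

\subsection{Proof of Theorem \ref{thm:partial}}\label{sec:proof1}
We prove a version in which the number of parts is a free parameter. Below, $N_0$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:full}
Let $N\ge N_0$, $q\ge0$, and $r$ be integers with $4q+12\log N\le r\le N/8$. There is a list $\cW$ of $M=4^qN^5$ signed partitions with $r$ parts such that
\[
 Q(\HP_\cW)\le\Big\lceil\frac{2q+6\log N}{\log(N/4r)}\Big\rceil
 \qquad\text{and}\qquad
 Q_q(\HP_\cW)>\frac{\sqrt r}{400}.
\]
Moreover, $\HP_\cW$ has randomized query complexity $O\big(\sqrt{r(q+\log N)}\big)$.
\end{theorem}

Three choices of $r$ are of interest.
\begin{itemize}
\item
Let $r=\lceil N^{1-2\epsilon}\rceil$. Under the hypotheses of Theorem \ref{thm:partial}, the conditions on $r$ hold for large $N$. Also $2q+6\log N\le8q$ and $\log(N/4r)\ge\frac85\epsilon\log N$. Theorem \ref{thm:partial} follows, with the qubit count given by Proposition \ref{prop:upper}.
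\item
Let $N=2^n$ and $r=N/8$. On the state $f/\sqrt N$, some projector $P_{w_x}$ has expectation $1$ if $\HP_\cW(f)=1$, and all have expectation at most $1/2$ if $\HP_\cW(f)=0$. Each copy can be prepared within a round by one query. A learner using $T$ copies therefore yields a $(q,T)$-algorithm for $\HP_\cW$, which proves Corollary \ref{coro:shadow}.
\item
Let $r=\lceil N^\alpha\rceil$ for a small constant $\alpha>0$, let $\log N\ll q\ll N^{\alpha/2}$, and let $k$ be the upper bound on $Q(\HP_\cW)$. Then $q=\frac12(1-\alpha-o(1))\,k\log N$. So almost half of the qubits allowed by Proposition \ref{prop:compress} are needed to use fewer than $N^{\alpha/2}/400$ queries.
\end{itemize}

The lower bound compares two distributions. Let $\mu_0$ be uniform on $H_N$. Let $\mu_1$ be the law of $f^{w_x,\gamma}$, where $x\in[M]$ and $\gamma\in H_r$ are uniform and independent. For use in Section \ref{sec:proof2}, we also allow each bit to be hidden in a product of $m$ bits. Let $\mu_b^{(m)}$ be the law of $y\in\{-1,1\}^{N\times m}$ obtained by drawing $f\sim\mu_b$ and then drawing $y$ uniformly subject to $\prod_{l}y_{i,l}=f_i$ for all $i$. In particular, $\mu_b^{(1)}=\mu_b$.

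\begin{proposition}\label{prop:dom}
Let $N\ge N_0$, $q\ge0$, and $1\le r\le N$. Let $\cW$ consist of $M=4^qN^5$ independent uniformly random signed partitions with $r$ parts. With probability at least $1/2$, the following holds for both $m=1$ and $m=N$:
\begin{equation}\label{eqn:dom}
 \bbE_{\mu_1^{(m)}}\,p\ \ge\ 0.72\;\bbE_{\mu_0^{(m)}}\,p
 \qquad\text{for all }p\in\cP\big(mN,\,2^q,\,\lfloor m\sqrt r/400\rfloor\big).
\end{equation}
\end{proposition}

Inequality \eqref{eqn:dom} has no additive error, so it can be summed over any number of records. This is why classical memory does not help.

\begin{proof}[Proof of Proposition \ref{prop:dom}]
We first describe the plan. A block is a nonnegative function of low degree. By hypercontractivity, its mean barely changes when we restrict it to the inputs compatible with a random partition. A block may still be tailored to some exceptional partitions, but it has only about $4^q$ parameters. When the list is much longer than that, no block is tailored to more than a small fraction of it. By nonnegativity, this fraction can be discarded.

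Fix $m\in\{1,N\}$. Put $d=2^q$, $T=\lfloor m\sqrt r/400\rfloor$, and $t=\sqrt r/200$.

\paragraph{Step 1. Reduction to Low-degree Functions on $H_N$.}
For $p\in\cP(mN,d,T)$, let $\bar p(f)$ be the mean of $p(y)$ over the matrices $y$ whose row products are $f$. The function $p$ has degree at most $2T$. A multilinear monomial in $y$ has conditional mean zero unless it is a product of complete rows. If it is a product of $j$ complete rows, its degree is $jm$ and it equals a monomial of degree $j$ in $f$. Hence $\bar p$ is nonnegative and has degree at most $2T/m\le t$.

For a signed partition $w$, define $\Lambda_p(w)=\bbE_{\gamma\in H_r}\,\bar p(f^{w,\gamma})$. Then
\begin{equation}\label{eqn:means}
 \bbE_{\mu_0^{(m)}}\,p=\bbE\bar p\qquad\text{and}\qquad\bbE_{\mu_1^{(m)}}\,p=\frac1M\sum_{x=1}^M\Lambda_p(w_x).
\end{equation}

\paragraph{Step 2. One Block and One Random Partition.}
Define the exceptional set $B_p=\{w:\Lambda_p(w)<0.9\,\bbE\bar p\}$. We claim that, for a uniformly random $w=(h,s)$,
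\begin{equation}\label{eqn:bad}
 \Pr[w\in B_p]\le0.1 .
\end{equation}
If $\bbE\bar p=0$, the set $B_p$ is empty. Otherwise we rescale so that $\bbE\bar p=1$. For fixed $h$ and $\gamma$, the random signs $s$ make $f^{w,\gamma}$ uniform in $H_N$. Thus $\bbE_w\Lambda_p(w)=1$.

For the second moment, fix $\gamma,\gamma'\in H_r$ and let $f=f^{w,\gamma}$ and $f'=f^{w,\gamma'}$. Over the choice of $w$, the pairs $(f_i,f_i')$ are independent for different $i$, and
\[
 \bbE f_i=\bbE f_i'=0,\qquad \bbE f_if_i'=\rho:=\frac1r\sum_{a=1}^r\gamma_a\gamma_a'.
\]
Expanding $\bar p$ into monomials gives $\bbE_w[\bar p(f)\bar p(f')]=\sum_\ell\rho^\ell\|\proj_\ell\,\bar p\|_2^2$.

Now average over independent uniform $\gamma,\gamma'$, so that the left side becomes $\bbE_w\Lambda_p(w)^2$. The variable $\rho$ is an average of $r$ independent uniform signs. Its odd moments vanish. Comparing its even moments term by term with those of a Gaussian, and then using the AM--GM inequality, we get
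\[
 \bbE\rho^{2j}\le\frac{1\cdot3\cdots(2j-1)}{r^j}\le\Big(\frac jr\Big)^j .
\]
The term $\ell=0$ equals $1$. Lemma \ref{lem:level} therefore yields
\begin{equation}\label{eqn:var}
 \Var_w\,\Lambda_p(w)=\sum_{j\ge1}\bbE\rho^{2j}\,\|\proj_{2j}\,\bar p\|_2^2
 \le\sum_{j\ge1}\Big(\frac jr\Big)^j\Big(\frac{2et}{j}\Big)^{2j}
 \le\sum_{j\ge1}\Big(\frac{4e^2}{200^2}\Big)^j<10^{-3}.
\end{equation}
Chebyshev's inequality gives \eqref{eqn:bad}.

\paragraph{Step 3. All Blocks at Once.}
Let $\theta$ list the real and imaginary parts of the entries of the matrices in \eqref{eqn:product}, and write $p=p_\theta$. The number of parameters is
\[
 2T(mN+1)d^2\le D:=4^qN^4 .
\]
Adding unused parameters, we take $\theta\in\RR^D$. Note that $M=ND$.

For fixed $y$, the value $p_\theta(y)$ is a real polynomial in $\theta$ of degree at most $2T\le N^2$. For fixed $w$, the function
\[
 g_w(\theta)=\Lambda_{p_\theta}(w)-0.9\,\bbE\bar p_\theta
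\]
is a linear combination of such values, so it is also a polynomial of degree at most $N^2$. We have $w\in B_{p_\theta}$ exactly when $g_w(\theta)<0$. By Lemma \ref{lem:warren}, the family $\{B_{p_\theta}:\theta\in\RR^D\}$ cuts out at most $(8eN^3)^D$ subsets from any $M$ signed partitions.

This family does not depend on $\cW$, so Lemma \ref{lem:vc} applies with $\eta=0.1$. Together with \eqref{eqn:bad}, it shows that
\begin{equation}\label{eqn:uniform}
 \big|\{x\in[M]:w_x\in B_p\}\big|\le0.2\,M\qquad\text{for all }p\in\cP(mN,d,T),
\end{equation}
except with probability at most $8\big(8eN^3e^{-N/3200}\big)^D$. This is less than $1/4$ for $N\ge N_0$.

\paragraph{Step 4. Concluding the Proof.}
Assume \eqref{eqn:uniform}. At least $0.8M$ terms of the sum in \eqref{eqn:means} are at least $0.9\,\bbE\bar p$, and the other terms are nonnegative. This gives \eqref{eqn:dom}. A union bound over the two values of $m$ finishes the proof.
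\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
Fix a list $\cW$ that satisfies \eqref{eqn:dom}. Since $\log(9M)\le2q+6\log N\le r/2$, the upper bounds follow from Propositions \ref{prop:upper} and \ref{prop:classical}.

Every input in the support of $\mu_1$ is positive. By Lemma \ref{lem:tail} and a union bound,
\begin{equation}\label{eqn:no}
 \Pr_{f\sim\mu_0}[\HP_\cW(f)=0]\ge1-M2^{-r/2}\ge1-1/N .
\end{equation}
Suppose that a $(q,T)$-algorithm with $T\le\sqrt r/400$ computes $\HP_\cW$. By Lemma \ref{lem:record}, inequality \eqref{eqn:dom} with $m=1$ applies to each of its records. Summing over the rejecting records, we obtain
\[
 \frac13\ge\Pr_{\mu_1}[\text{reject}]\ge0.72\,\Pr_{\mu_0}[\text{reject}]\ge0.72\cdot\frac23\Big(1-\frac1N\Big)>\frac13,
\]
a contradiction.
\end{proof}

\begin{remark}\label{rem:explicit}
An explicit list satisfying \eqref{eqn:dom} would have strong consequences in algebraic complexity. If $Mr^k<\binom Nk$, linear algebra produces a nonzero homogeneous multilinear polynomial $g$ of degree $k$ that vanishes on the ranges of all $P_{w_x}$. Then $|g|^2$ violates the inequality in \eqref{eqn:dom}, so $g$ has no algebraic branching program of width $2^q$ and length at most $\sqrt r/400$. Explicit versions of our theorems may therefore need a different argument.
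\end{remark}

\subsection{Proof of Theorem \ref{thm:total}}\label{sec:proof2}
\begin{proof}
Following \cite{ABK}, we use the answers to several instances of a partial function as the address of a cell that certifies those answers. An algorithm with few qubits cannot guess the address, and hence cannot find the cell. The necessary direct product bound comes from the multiplicative form of \eqref{eqn:dom}.

Let $r=\lfloor N/8\rfloor$, so that the hypotheses of Theorem \ref{thm:full} hold. Fix a list $\cW$ that satisfies \eqref{eqn:dom}, and put $F=\HP_\cW$ and $c=\lceil8\log N\rceil$.

\paragraph{Step 1. The Total Function.}
The input consists of matrices $y^1,\dots,y^c\in\{-1,1\}^{N\times N}$ and a table with one cell for each $b\in\{0,1\}^c$. Cell $b$ holds a flag in $\{-1,1\}$ and an array $u_b\in\{-1,1\}^{c\times N\times N}$. There are $N^{O(1)}$ bits in total. Let $f^j\in H_N$ be the vector of row products of $y^j$. We set $G=1$ if the following three conditions hold, and $G=0$ otherwise.
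\begin{enumerate}
\item Every $f^j$ is in the domain of $F$. Write $b=(F(f^1),\dots,F(f^c))$.
\item The flag of cell $b$ is $-1$.
\item With the convention $u_b(j,i,0)=1$, we have
\begin{equation}\label{eqn:checks}
 u_b(j,i,l)=u_b(j,i,l-1)\,y^j_{i,l}\qquad\text{for all }j\in[c]\text{ and }i,l\in[N].
\end{equation}
\end{enumerate}
Note that \eqref{eqn:checks} implies $u_b(j,i,N)=f^j_i$.

\paragraph{Step 2. The Upper Bound.}
A query to $f^j$ is a product of $N$ queries to $y^j$. Run the algorithm of Proposition \ref{prop:upper}, with $k=O(q)$, on each $f^j$, and take the majority of $O(\log c)$ runs. This gives a string $b$, which is correct with probability at least $0.9$ if condition 1 holds.

Next, read the flag of cell $b$ and the $cN$ entries $\tilde f^j_i=u_b(j,i,N)$. Reject unless the flag is $-1$ and, for all $j$, the value $F(\tilde f^j)$ is defined and equals $b_j$. Finally, use Grover search \cite{Grover} to look for a violated equation in \eqref{eqn:checks}, and accept if none is found. With $O(\sqrt c\,N)$ queries, the search finds a violation with probability at least $2/3$ if there is one.

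If $G=1$, the algorithm accepts whenever $b$ is correct. If $G=0$ and the classical checks pass, then some equation is violated, since otherwise $\tilde f^j=f^j$ for all $j$ and conditions 1--3 would hold. The algorithm uses $O(qNc\log c)=O(qN\log^2N)$ queries and $O(q\log N)$ qubits.

\paragraph{Step 3. The Address Is Hard to Guess.}
For $b\in\{0,1\}^c$, let $\nu_b$ be the distribution in which the matrices $y^j\sim\mu_{b_j}^{(N)}$ are independent and all table entries are $1$. Consider any $(q,T)$-algorithm with $T\le N\sqrt r/400$ that outputs a guess $\beta(z)\in\{0,1\}^c$ from its record $z$. Let $\pi_b(z)$ be the probability of $z$ under $\nu_b$.

Fix all input bits outside $y^j$. By Lemma \ref{lem:record}, the probability of $z$, as a function of $y^j$, belongs to $\cP(N^2,2^q,T)$. Apply \eqref{eqn:dom} with $m=N$ and average over the fixed bits. This shows that $\pi_{b'}(z)\ge0.72\,\pi_b(z)$ whenever $b'$ is obtained from $b$ by changing one $0$ to $1$. Hence $\pi_b(z)\le0.72^{-c}\,\pi_{(1,\dots,1)}(z)$ for all $b$. For uniform $b$, the probability of a correct guess is therefore
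\begin{equation}\label{eqn:guess}
 2^{-c}\sum_z\pi_{\beta(z)}(z)\le1.44^{-c}\sum_z\pi_{(1,\dots,1)}(z)\le2^{-c/2}\le N^{-4}.
\end{equation}

\paragraph{Step 4. Concluding the Proof.}
Suppose that a $(q,T)$-algorithm with $T\le N\sqrt r/400$ computes $G$. Draw $b$ uniformly and draw the input from $\nu_b$. All flags equal $1$, so $G=0$. By \eqref{eqn:no}, with probability at least $1-c/N\ge1/2$ we have $F(f^j)=b_j$ for all $j$. In that event, a change confined to cell $b$ makes $G=1$, so Lemma \ref{lem:hybrid} applies with $J$ equal to this cell.

Averaging over $b$ and the input, we find a fixed round $t$ at which measuring the address register gives a position in cell $b$ with probability at least
\[
 \frac{1}{72T^2}\ge N^{-3}.
\]
Stop the algorithm at round $t$, make this measurement, and output the index of the observed cell (or an arbitrary string if the position is outside the table). This is a guessing algorithm of the kind considered in Step 3, and it contradicts \eqref{eqn:guess}. Thus $Q_q(G)>N\sqrt r/400=\Omega(N^{3/2})$.
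\end{proof}

\appendix
\section{Proofs of Two Lemmas from Section \ref{sec:background}}\label{sec:appendix}

\subsection{Proof of Lemma \ref{lem:level}}
\begin{proof}
We may assume $\ell\le t$, since the higher components vanish. Nonnegativity gives $\|p\|_1=1$, so $\|p\|_2\le e^t$ by Lemma \ref{lem:hyper}. For $0<\rho\le1$, H\"older's inequality with $\vartheta=2\rho/(1+\rho)$ gives
\[
 \|p\|_{1+\rho}\le\|p\|_1^{1-\vartheta}\|p\|_2^{\vartheta}\le e^{2\rho t}.
\]
By Lemma \ref{lem:hyper} again, $\|\proj_\ell\,p\|_2^2\le\rho^{-\ell}e^{4\rho t}$. Take $\rho=\ell/(4t)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tail}}
\begin{proof}
Let $g$ be a standard Gaussian vector in $\RR^N$. Using $\cosh a\le e^{a^2/2}$ in each coordinate,
\[
 \bbE_f\,e^{\|Pf\|^2/4}=\bbE_g\bbE_f\,e^{\langle Pg,f\rangle/\sqrt2}\le\bbE_g\,e^{\|Pg\|^2/4}=2^{\mathrm{rank}(P)/2}\le2^{r/2}.
\]
Markov's inequality gives $\Pr[\|Pf\|^2>4r]\le2^{r/2}e^{-r}\le2^{-r/2}$.
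\end{proof}

\end{document}
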